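\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tGL}{\widetilde{\mathrm{GL}}}
\newcommand{\tSL}{\widetilde{\mathrm{SL}}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tK}{\widetilde K}
\newcommand{\tT}{\widetilde T}
\newcommand{\s}{\mathbf s}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sL}{\mathscr L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
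\newtheorem{corollary}[proposition]{Corollary}

\title{The metaplectic fundamental lemma of Jacquet and Mao\\ in residual characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The relative trace formula of Jacquet \cite{J1} and Mao \cite{M} compares orthogonal periods on $\GL_r$ with Whittaker coefficients on the double cover of $\GL_r$. Jacquet proved its fundamental lemma for $r=2$ and Mao for $r=3$. Do \cite{D1} proved it in every rank, for the unit element, over local fields of odd positive characteristic; see \cite{D2} and its references for his later extensions. Mao and Wan \cite{MW}, working in odd residual characteristic, have announced that their method for the Friedberg--Jacquet comparison also applies to this one.

In residual characteristic $p=2$ the cover does not split over the maximal compact subgroup, so the metaplectic test function of Jacquet and Mao does not exist. Every number field has such places. In this paper we find the replacement for that function and prove the fundamental lemma over every finite extension of $\mathbb Q_2$, in every rank, for the whole spherical Hecke algebra. The proof covers odd $p$ as well, so we state the result uniformly.

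Let $F$ be a non-archimedean local field of characteristic $\ne2$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field of order $q$. Fix an additive character $\Psi$ of conductor $\OO$ and put $\psi(x)=\Psi(x/2)$. Write $(a,b)$ for the Hilbert symbol and $\gamma(a)$ for the Weil index of $x\mapsto\psi(ax^2)$, so that $\gamma(ab)\gamma(1)=\gamma(a)\gamma(b)(a,b)$.

Let $G=\GL_r(F)$, $K=\GL_r(\OO)$ and $m=\lfloor r/2\rfloor$. Let $T$, $N$, $\bar N$ be the diagonal, upper unipotent and lower unipotent subgroups, $\delta(t)=\prod_{i<j}|t_i/t_j|$, and $\theta(n)=\psi(\sum n_{i,i+1})$. Let $S\subset G$ be the set of symmetric matrices. Haar measures give volume one to $\OO$, $K$ and $N(\OO)$. Let $\tG$ be the Kazhdan--Patterson double cover, with the section $\s$ recalled in \S\ref{ss:cover}. Unipotent elements are identified with their canonical lifts, and all functions on $\tG$ are genuine. For $\phi\in C_c^\infty(S)$, $f\in C_c^\infty(\tG)$ and $t\in T$ put
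\[
I(\phi,t)=\int_N\phi({}^tn\,t\,n)\,\theta^2(n)\,dn,\qquad
J(f,t)=\int_{N\times N}f({}^tn\,\s(t)\,n')\,\theta(nn')\,dn\,dn'.
\]
We say that $f$ \emph{matches} $\phi$ if, for all $t\in T$,
\[
J(f,t)=\mathfrak t(t)\,I(\phi,t),\qquad\text{where}\quad
\mathfrak t(t)=\delta(t)^{-1/4}\prod_{i=1}^r\gamma(t_i)^{r-i}.
\]
We use the cell $\bar NTN$ rather than $Nw_0TN$. The shape of $\mathfrak t$ depends on this choice and on the section.

The group $K(4)=\{k\in K:k\equiv1\bmod 4\}$ lifts to a normal subgroup of $\tK$ (Lemma~\ref{l:split}). Let $\Theta$ be the exceptional representation of $\tG$ (\S\ref{ss:exc}). For odd $r$ there are several, and we take the one with central character $\s(z)\mapsto(\gamma(2z)/\gamma(2))^{r(r-1)/2}$. Put
\[
\rho=\Theta^{K(4)} .
\]
This is a finite-dimensional representation of $\tK$. A \emph{coefficient} of $\rho$ is a linear combination of its matrix coefficients, extended by zero to $\tG$. The coefficients form a convolution algebra, with unit $e_\rho$.

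Let $\cH$ be the spherical Hecke algebra of $G$, with Satake transform $h\mapsto\hat h$. It acts on functions on $S$ by $(\phi*h)(s)=\int_G h(g)\phi({}^tg^{-1}sg^{-1})\,dg$. Let $\widetilde{\cH}$ be the algebra of $f\in e_\rho*C_c^\infty(\tG)*e_\rho$ that are invariant under conjugation by $\tK$ and supported where $\val\det$ is even. For a genuine irreducible representation $\sigma$ of $\tT$, let $z(\sigma)\in(\mathbb C^\times)^r$ be the tuple of scalars by which the central elements $\s(\diag(1,\dots,\varpi^2,\dots,1))$ act. Write $\Ind\sigma$ for the normalized principal series.

\begin{proposition}\label{p:satake}
The representation $\rho$ is irreducible. There is a unique isomorphism $h\mapsto\tilde h$ of $\cH$ onto $\widetilde{\cH}$ such that $\pi(\tilde h)=\hat h(z(\sigma))\,\pi(e_\rho)$ for every $\pi=\Ind\sigma$.
\end{proposition}

Results of this kind for $p=2$ are due to Loke--Savin \cite{LS}, Hiraga--Ikeda \cite{HI} and Takeda--Wood \cite{TW} for $\mathrm{SL}_2$ and symplectic groups, and to Karasiewicz--Takeda \cite{KT} for simply laced, simply connected groups. The version for $\GL_r$ will come out of our argument.

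We treat two functions on $S$, which coincide for odd $p$. The first is that of Jacquet and Mao, $\phi_0=\one_{S\cap K}$. The second, $\phi_1$, is the characteristic function of the Gram matrices of non-degenerate quadratic forms over $\OO$. These are the integral symmetric matrices with diagonal entries in $2\OO$ and determinant in $\OO^\times$ ($r$ even) or $2\OO^\times$ ($r$ odd).

For an integer $j$, let $d_j\in T$ have $i$-th entry $2$ if $i\equiv j\bmod 2$ and $1$ otherwise. Define a character of $N(\OO)$ by
\[
\vartheta_j(n)=\Psi\Bigl(-\frac14\sum_{i\equiv j\ (2)}n_{i,i+1}\Bigr).
\]
For a function $f$ on $\tG$ define two twisted translates by
\[
f^{(0)}\bigl(\s(d_r)\,g\,\s(d_r^{-1})\bigr)=(2,\det g)^{\lfloor\frac{r-1}2\rfloor}f(g),\qquad
f^{(1)}\bigl(\s(d_1)\,g\,\s(\tfrac12d_1)\bigr)=(2,\det g)^{m}f(g).
\]
Finally put $\tau^\circ=\diag(1,-1,1,-1,\dots)$ and $t^\circ=\diag(2,-\frac12,2,-\frac12,\dots)$.

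\begin{thmA}
Let $F$ be any non-archimedean local field of characteristic $\ne2$, and let $r\ge1$.
\begin{enumerate}
\item There is a unique coefficient $B_0$ of $\rho$ such that
\[
B_0({}^tn\,k\,n')=\vartheta_r(n)\vartheta_{r+1}(n')B_0(k),\qquad B_0(\s(\diag(1,\dots,1,u)))=1
\]
for all $n,n'\in N(\OO)$, $k\in\tK$ and $u\in\OO^\times$. For every $h\in\cH$,
\[
(B_0*\tilde h)^{(0)}\quad\text{matches}\quad\gamma(1)^{-r(r-1)/2}\,\phi_0*h .
\]
\item There is a unique coefficient $B_1$ of $\rho$ such that $B_1({}^tn\,k\,n')=\vartheta_1(nn')B_1(k)$ and $B_1(\s(\tau^\circ))=1$. For every $h\in\cH$,
\[
(B_1*\tilde h)^{(1)}\quad\text{matches}\quad\frac{\Psi(1/2)^m}{\delta(t^\circ)\,\mathfrak t(t^\circ)}\,\phi_1*h .
\]
\end{enumerate}
\end{thmA}

For odd $p$ we have $K(4)=K$, the space $\rho$ is a line, and $B_0=B_1$ is the function given by the canonical splitting of $K$. The case $h=\one_K$ is then the identity of Jacquet and Mao, in our normalization. For $F=\mathbb Q_2$ and $r=2$, the theorem is a local form of Kohnen's identity \cite{Ko} between plus-space Kloosterman sums and sums over roots of quadratic congruences. We know of no earlier fundamental lemma for this comparison with $p=2$ and $r\ge3$. As in \cite{D1}, only the regular orbits are considered.

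The geometric method of \cite{D1} is not available, because there is no metaplectic double cover in characteristic $2$. We deduce Theorem A from the following transfer theorem. For $x,y\in\tG$ write ${}_xf_y(g)=f(x^{-1}gy^{-1})$.

\begin{thmB}
Let $B$ be a coefficient of $\rho$ and let $x,y\in\tG$. There is a unique $K$-invariant $\phi\in C_c^\infty(S)$ matched by ${}_xB_y$, and ${}_x(B*\tilde h)_y$ matches $\phi*h$ for all $h\in\cH$. On the support of $\phi$, one has $|\det s|=|\det xy|$, and $s_{11}$ lies in the fractional ideal of $(1,1)$-entries of $xM_r(\OO)y$.
\end{thmB}

The strategy goes back to Jacquet \cite{J2}, who used intermediate orbital integrals to show that Fourier transforms on two spaces induce the same transform of Kloosterman integrals. Offen \cite{Of} proved an inversion formula of this type for symmetric matrices. Mao and Wan \cite{MW} work in a Hilbert space of orbital functions and single out its unramified part by gamma factors; Section~2 is close to their work in this respect.

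On $S$ we use the Godement--Jacquet transform. On $\tG$ we use the action of a Weyl element on the Shalika model of the exceptional representation of $\tGL_{2r}$, a model studied by Kaplan and by Kaplan--M\"ollers \cite{KM}. The two induce the same unitary operator $\cF$. The point for $p=2$ is that certain vectors of level $4$ have orbital integrals that are extremal for an uncertainty principle attached to $\cF$. We show that every extremal function comes from a $K$-invariant function on $S$. No Kloosterman sum has to be evaluated.

Section~2 studies $I$ and proves the uncertainty principle. Section~3 collects facts about $\tG$. Section~4 studies $J$ and constructs the extremal functions. Section~5 proves Theorem B and Proposition~\ref{p:satake}, and Section~6 deduces Theorem A.

\section{The integral $I$}

\subsection{A Parseval formula}

With additive measures $ds$ and $dt$, put $L^2(S)=L^2(S,|\det s|^{-1/2}ds)$ and $\sL=L^2(T,|\det t|^{-1/2}dt)$. The group $G$ acts unitarily on $L^2(S)$ by $R(g)\phi(s)=|\det g|^{r/2}\phi({}^tgsg)$. Put
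\[
\cI\phi(t)=\prod_i\bigl(|t_i|^{1/2}\gamma(t_i)\bigr)^{r-i}\,I(\phi,t).
\]
Then $\cI(R(n)\phi)=\theta^{-2}(n)\cI\phi$ for $n\in N$, and $\cI(C_c^\infty(S))\supset C_c^\infty(T)$. Let $P\subset G$ be the stabilizer of the first standard column vector $e_1$. A \emph{shell} is a set on which $\val\det$ is constant.

\begin{lemma}\label{l:parseval}
For a suitable invariant measure on $N\backslash P$, all $\phi\in C_c^\infty(S)$ and all measurable $E\subset F$,
\[
\|\one_E(s_{11})\phi\|^2=\int_{N\backslash P}\|\one_E(t_1)\,\cI(R(g)\phi)\|^2\,dg .
\]
\end{lemma}

\begin{proof}
Write $s={}^tu\diag(t_1,s')u$ with $u=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $x\in F^{r-1}$, so that $ds=|t_1|^{r-1}dt_1\,ds'\,dx$. Let $\phi_{t_1,y}(s')=\int\phi(s)\Psi(xy)\,dx$. By Plancherel's formula the left side is $\int_E|t_1|^{r-3/2}\int\|\phi_{t_1,y}\|^2\,dy\,dt_1$. For $g\in\GL_{r-1}(F)$,
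\[
\bigl(R(\diag(1,g))\phi\bigr)_{t_1,e_1}=|\det g|^{-1/2}R(g)\phi_{t_1,g^{-1}e_1}.
\]
Thus the $y$-integral is the integral of $\|(R(\diag(1,g))\phi)_{t_1,e_1}\|^2$ over the quotient of $\GL_{r-1}(F)$ by the stabilizer of $e_1$. Conclude by induction on $r$.
\end{proof}

Hence, for each compact open subgroup $\Gamma$, the map $\cI$ extends to a bounded map $\cI_\Gamma:L^2(S)^\Gamma\to\sL$, and the lemma remains true on $L^2(S)^\Gamma$.

Let $\cH^+\subset\cH$ consist of the functions supported in $M_r(\OO)$. Let $h_i$ be the characteristic function of $\{g\in M_r(\OO):\val\det g=i\}$. Then $\hat h_i$ is $q^{i(r-1)/2}$ times the complete symmetric polynomial of degree $i$. We have $\cH^+=\mathbb C[h_1,\dots,h_r]$, and $\cH$ is obtained from it by inverting $\one_{\varpi K}$.

For dominant $\mu\in\mathbb Z^r$, let $\hat s_\mu$ be the Schur function and $s_\mu\in\cH$ the corresponding element. Shintani's recursion \cite{Sh}, which is valid for a Whittaker functional on any smooth representation, gives
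\begin{equation}\label{e:shintani}
\cI(R(\varpi^\mu)\phi)=\delta(\varpi^\mu)^{1/2}\,\cI(R(s_\mu)\phi)\qquad(\phi\in L^2(S)^K).
\end{equation}
The left side vanishes for non-dominant $\mu$. For $\phi\in L^2(S)^K$, Lemma~\ref{l:parseval} therefore becomes
\begin{equation}\label{e:parsevalK}
\|\one_E(s_{11})\phi\|^2=C\sum_{0=\mu_1\ge\dots\ge\mu_r}q^{\mu_1+\dots+\mu_r}\,\|\one_E(t_1)\,\cI(R(s_\mu)\phi)\|^2
\end{equation}
with $C>0$. Each $R(s_\mu)\phi$ in this sum has the form $\phi*h$ with $h\in\cH^+$. This proves:

\begin{corollary}\label{c:support}
Let $\phi\in L^2(S)^K$ and let $\mathfrak a$ be a fractional ideal. If $\cI(\phi*h)$ is supported in $\{t_1\in\mathfrak a\}$ for all $h\in\cH^+$, then $\phi$ is supported in $\{s_{11}\in\mathfrak a\}$.
\end{corollary}

\subsection{The transform $\cF$}\label{ss:F}

For $a\in T$ and $0<j<r$ put $X_j(a)=a+E_{j,j+1}+E_{j+1,j}$, and put $X_0(a)=X_r(a)=a$. Let $\sL_j=L^2(T,|\det X_j(a)|^{-1/2}da)$. Define $\cF_j:\sL_j\to\sL_{j-1}$, acting on the $j$-th variable only, by
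\[
(\cF_j\Omega)(\dots,\epsilon y^2+a_{j-1}^{-1},\dots)=\gamma(\epsilon)|\epsilon|^{1/2}\int_F\Omega(\dots,\epsilon x^2+a_{j+1}^{-1},\dots)\,\Psi(\epsilon xy)\,dx .
\]
Here $\epsilon\in F^\times$ and $a_0^{-1}=a_{r+1}^{-1}=0$. If $a_j=\epsilon x^2+a_{j+1}^{-1}$, then $\det X_j(a)=\epsilon x^2\prod_{i\ne j}a_i$, and similarly for $X_{j-1}$. So $\cF_j$ is a direct sum, over the square classes of $\epsilon$, of Fourier transforms of even functions, and it is unitary. Put
\[
\cF=\cF_1\cdots\cF_r,\qquad \cK\Omega(t)=\prod_i\bigl(|t_i|^{1/2}\gamma(t_i)\bigr)^{-1}(\cF\Omega)(t^{-1}).
\]
Both are unitary operators on $\sL$.

Let $Q$ be a non-degenerate quadratic form, with bilinear form normalized by $Q(x,x)=Q(x)$. Write $x_{ij}(b)=1+bE_{ij}$. In the Weil representation $\omega_Q$ of $\tSL_2(F)$, the element $x_{12}(b)$ acts by multiplication by $\psi(bQ(x))$. The element $w=x_{12}(1)x_{21}(-1)x_{12}(1)$ acts by
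\[
w\varphi(y)=\gamma(Q)\int\varphi(x)\Psi(Q(x,y))\,dx,
\]
with the self-dual measure. The operator defining $\cF_j$ is $\omega_{\epsilon x^2}(w)$.

Fix $s_0\in S$, with quadratic form $Q_0$ and orthogonal group $H$. For $\xi\in C_c^\infty(M_r(F))$ define $\phi_\xi({}^tgs_0g)=\int_H\xi(hg)\,dh$, and $\phi_\xi=0$ off the orbit of $s_0$. This function is locally constant on $S$ and has bounded support. Let $w_j$ be $\omega_{Q_0}(w)$ applied to the $j$-th column.

Let $N^j$ be the group of block diagonal matrices of type $(j,r-j)$ whose first block is upper unipotent and whose second block is lower unipotent. Put $\theta_j(u)=\psi(\sum_{i<j}u_{i,i+1}-\sum_{i>j}u_{i+1,i})$. When $\det X_j(a)\ne0$, define
\[
\cI_j\phi(a)=\prod_{i\le j}\bigl(|a_i|^{\frac12}\gamma(a_i)\bigr)^{j-i}\prod_{i>j}\bigl(|a_i|^{\frac12}\gamma(a_i)^{-1}\bigr)^{i-j-1}\int_{N^j}\phi({}^tuX_j(a)u)\,\theta_j^2(u)\,du .
\]
Thus $\cI_r=\cI$.

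\begin{proposition}\label{p:hankelI}
We have $\cI_{j-1}\phi_{w_j\xi}=\cF_j\,\cI_j\phi_\xi$.
\end{proposition}

\begin{proof}
Fix $\epsilon$ and the $a_i$ with $i\neq j$. For $x\in F^\times$ and $c=(c_i)_{i\ne j}\in F^{r-1}$ put
\[
t(x)=\diag(a_1,\dots,a_{j-1},\epsilon x^2,a_{j+1},\dots,a_r),\qquad y(c)=1+\sum_{i\ne j}c_iE_{ij},
\]
and $\varphi_\xi(c,x)=\phi_\xi({}^ty(c)\,t(x)\,y(c))$. This is zero unless $Q_0$ has an orthogonal basis $(v_i)$ with Gram matrix $t(1)$. In that case
\[
\varphi_\xi(c,x)=\int_H\xi\Bigl(hv_1,\dots,h\bigl(xv_j+\textstyle\sum c_iv_i\bigr),\dots,hv_r\Bigr)\,dh .
\]
The vectors $hv_i$ with $i\ne j$ stay bounded, and $\pm hv_j$ is a fixed multiple of their cross product. So $h$ runs over a fixed compact set. Hence $\varphi_\xi$ is a Schwartz function of $(c,x)$, and $\varphi_{w_j\xi}=\omega_Q(w)\varphi_\xi$ for $Q=\epsilon x^2+\sum a_ic_i^2$.

Put $c^\pm=a_{j\pm1}^{-1}e_{j\pm1}$. The matrix ${}^ty(c^+)t(x)y(c^+)$ is $X_j(a)$ with $a_j=\epsilon x^2+a_{j+1}^{-1}$. The matrix ${}^ty(c^-)t(x)y(c^-)$ is $X_{j-1}(a)$ with $a_j=\epsilon x^2+a_{j-1}^{-1}$. Let $F^<$ and $F^>$ be the spaces of vectors $c$ supported on $i<j$ and on $i>j$. Fourier inversion gives, for any Schwartz function $\varphi$,
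\begin{equation}\label{e:inv}
\int_{F^>}(\omega_Q(w)\varphi)(c^-+c,\cdot)\Psi(-c_{j+1})\,dc
=C\,\omega_{\epsilon x^2}(w)\int_{F^<}\varphi(c^++c,\cdot)\Psi(c_{j-1})\,dc,
\end{equation}
where $C=\prod_{i<j}\gamma(a_i)|a_i|^{1/2}\prod_{i>j}\gamma(a_i)|a_i|^{-1/2}$ and $c_0=c_{r+1}=0$.

Let $N'=N^j\cap N^{j-1}$. Then $N^j=y(F^<)N'$ and $N^{j-1}=y(F^>)N'$, and $\theta_j=\theta_{j-1}$ on $N'$. Right translation by $u\in N'$ commutes with $w_j$. Apply \eqref{e:inv} to the translates of $\xi$ and integrate over $u\in N'$ against $\theta_j^2$. Deleting the $j$-th row and column shows that $u$ runs over a compact set independent of $(c,x)$. The constant $C$ is exactly the ratio of the normalizing factors of $\cI_j$ and $\cI_{j-1}$.
\end{proof}

\subsection{An uncertainty principle}

The following is a standard consequence of the integrability criterion of \cite{GO}.

\begin{lemma}
The representation $L^2(S)$ is tempered.
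\end{lemma}

\begin{proof}
Let $\Xi$ be Harish-Chandra's function on $G$, and let $H$ have Witt index $k$. By the Cartan decomposition of $H$ and the usual bound on $\Xi$, the integral $\int_H\Xi$ is majorized by a multiple of $\sum_{\mu\in\mathbb N^k}q^{-|\mu|}(1+|\mu|)^C$. Indeed, the $i$-th exponent is $r+1-2i$ for the decay of $\Xi$ and $r-2i$ for the growth of the volume. So $\Xi_H(g)=\int_H\Xi(hg)\,dh$ is a positive function on $H\backslash G/K$ with $\int_K\Xi_H(xkg)\,dk=\Xi_H(x)\Xi(g)$. A multiple of $\Xi_H$ dominates any element of $C_c^\infty(H\backslash G)$. The matrix coefficients of such elements are therefore $O(\Xi)$, and \cite{CHH} applies.
\end{proof}

For an irreducible tempered $\pi$, put $X=q^{-s}$ and $L_\pi(X)=L(\frac12+s,\pi^\vee)$. This is a product of at most $r$ factors $(1-\alpha X)^{-1}$ with $|\alpha|\le q^{-1/2}$. The Godement--Jacquet factor \cite{GJ} is
\[
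\gamma_\pi(X)=\gamma(\tfrac12+s,\pi^\vee,\Psi)=\varepsilon_\pi X^{c(\pi)}L_{\pi^\vee}(X^{-1})/L_\pi(X).
\]
Here $c(\pi)\ge0$, with equality only if $\pi$ is unramified \cite{JPSS}. Decompose $L^2(S)$ as a direct integral. For $|X|=1$ let $\cG(X)$ be the unitary operator acting on the fibre at $\pi$ by $\gamma_\pi(X)$. For $|Y|=1$ let $M(Y)$ be multiplication by $Y^{\val\det}$, on $L^2(S)$ or on $\sL$.

\begin{lemma}\label{l:GJ}
We have $M(Y)\cG(1)=\cG(Y^2)M(Y)$. On smooth vectors, $\cI\,\cG(1)=\cK\,\cI$ and $\cI M(Y)=M(Y)\cI$.
\end{lemma}

\begin{proof}
Let $\xi\in C_c^\infty(G)$. Put $\hat\xi(z)=\int\xi(x)\Psi(\tr xz)\,dx$ and $\xi'(g)=|\det g|^{-r}\hat\xi(g^{-1})$. Both $\xi$ and $\xi'$ are left invariant under some compact open subgroup; let $\xi_0$ be its normalized characteristic function. Then
\[
\phi_\xi=\int_G\xi(g)|\det g|^{r/2}R(g^{-1})\phi_{\xi_0}\,dg,
\]
and the same holds for the restriction of $\xi'$ to any shell. The functional equation of \cite{GJ} reads
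\[
\int\xi'(g)|\det g|^{r/2+s}\pi(g^{-1})\,dg=\gamma_\pi(X)\int\xi(g)|\det g|^{r/2+s}\pi(g^{-1})\,dg
\]
for large $|X|$. The Laurent expansion of $\gamma_\pi$ at infinity converges on $|X|=1$. Comparing coefficients, we see that the $i$-th Fourier coefficient of $\cG(X)$ raises $\val\det$ on $S$ by $2i$, and that $\cG(1)\phi_\xi=\phi_{\xi'}$. As $s_0$ and $\xi$ vary, the $\phi_\xi$ span $C_c^\infty(S)$. This proves the first identity.

From the definitions,
\[
\phi_{\xi'}(s)=\gamma(Q_0)^{-r}|\det s|^{-r/2}\phi_{w_1\cdots w_r\xi}(s^{-1}).
\]
Also $\gamma(Q_0)=\prod\gamma(t_i)$ for $t$ in the orbit of $s_0$. The substitution $u={}^tn^{-1}$ gives
\[
\cI\phi_{\xi'}(t)=\prod_i(|t_i|^{1/2}\gamma(t_i))^{-1}\,\cI_0\phi_{w_1\cdots w_r\xi}(t^{-1}),
\]
which is $\cK\cI\phi_\xi(t)$ by Proposition~\ref{p:hankelI}. The second identity follows by continuity, and the third is clear.
\end{proof}

Say that $\Omega\in\sL$ has \emph{level} $k$ if $\Omega$ is supported in $\{\val\det\ge k\}$ and $\cF\Omega$ is supported in $\{\val\det\ge-k\}$. The second condition means that $\cK\Omega$ is supported in $\{\val\det\le k\}$.

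\begin{proposition}\label{p:level}
Let $\Omega$ have level $k$, and let $\Omega_i$ be its restriction to the shell $\val\det=k+i$. There is a unique $\phi\in L^2(S)^K$ with $\cI\phi=\Omega_0$. It is supported on $\val\det=k$, and for all $i\ge0$,
\[
\Omega_{2i}=\cI(\phi*h_i),\qquad\Omega_{2i+1}=0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the analogue in $L^2(S)$.} Suppose that $\Phi\in L^2(S)$ is supported in $\{\val\det\ge k\}$ and $\cG(1)\Phi$ in $\{\val\det\le k\}$. Let $A(Y)$ and $A'(Y)$ be the components at $\pi$ of $Y^{-k}M(Y)\Phi$ and $Y^{-k}M(Y)\cG(1)\Phi$. For almost every $\pi$ these are square-summable power series, in $Y$ and in $Y^{-1}$ respectively. By Lemma~\ref{l:GJ},
\[
\varepsilon_\pi Y^{2c(\pi)}L_\pi(Y^2)^{-1}A(Y)=L_{\pi^\vee}(Y^{-2})^{-1}A'(Y).
\]
The left side involves only exponents $\ge2c(\pi)$ and the right side only exponents $\le0$. So $A=0$ if $\pi$ is ramified, and $A(Y)=L_\pi(Y^2)A(0)$ otherwise. Thus $\Phi$ lies in the closed span of the translates of $L^2(S)^K$. If $\Phi$ is $K$-invariant, with restriction $\phi$ to $\val\det=k$, then $\Phi=\sum_i\phi*h_i$. Indeed, the operator $\phi\mapsto\sum X^i\phi*h_i$ acts at $\pi$ by $L_\pi(X)$.

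\emph{Step 2: $\cI_K$ is bounded below.} The map $\cI_K$ intertwines the unitary operators of Lemma~\ref{l:GJ}. Hence $\cI_K^*\cI_K$ commutes with $M(Y)$ and $\cG(1)$, so with every $\cG(X)$. The functions $\pi\mapsto\gamma_\pi(X)$ separate the tempered unramified representations, because the poles of $\gamma_\pi$ determine the Satake parameter. By the Stone--Weierstrass theorem, $\cI_K^*\cI_K$ commutes with $\cH$. It follows that
\[
\|\cI(R(s_\mu)\phi)\|\le\|R(s_\mu)\|\,\|\cI\phi\|\le\hat s_\mu(1,\dots,1)\,\|\cI\phi\| .
\]
The last factor $\hat s_\mu(1,\dots,1)$ is polynomial in $\mu$, so \eqref{e:parsevalK} gives $\|\phi\|\le C\|\cI\phi\|$. Thus $\cI_K$ is injective and its image $\sL^\circ$ is closed.

\emph{Step 3: $\Omega\in\sL^\circ$.} The space $\sL^\circ$ is stable under $\cK^{\pm1}$ and all $M(Y)$. So the projection $\Omega'$ of $\Omega$ to its orthogonal complement has level $k$. For any $\Gamma$, the vector $\cI_\Gamma^*\Omega'$ satisfies the hypotheses of Step 1. It is also orthogonal to all translates of $L^2(S)^K$, since $\cI$ maps these into $\sL^\circ$ by \eqref{e:shintani} and the Iwasawa decomposition. Hence $\cI_\Gamma^*\Omega'=0$ for every $\Gamma$. So $\Omega'$ is orthogonal to $C_c^\infty(T)$ and vanishes.

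We can now write $\Omega=\cI\Phi$ with $\Phi\in L^2(S)^K$. By injectivity, $\Phi$ satisfies the hypotheses of Step 1, which gives the result.
\end{proof}

\subsection{Leading terms}

The next lemma is a form of Beli's observation \cite{Be} that a quadratic lattice is determined by a basis of norm generators.

\begin{lemma}\label{l:leading}
Let $0\ne\phi\in C_c^\infty(S)^K$. Among the $t\in T$ whose $N$-orbit meets the support of $\phi$, choose one with $(\val t_1,\dots,\val t_r)$ lexicographically minimal. Then $\{n:\phi({}^tntn)\ne0\}$ is a single coset $nN(\OO)$, and so $I(\phi,t)\ne0$. Moreover, $C_c^\infty(S)^K$ is a torsion-free $\cH$-module.
\end{lemma}

\begin{proof}
A minimal $t$ exists because the principal minors are bounded on the support. Let $Q$ be the form with matrix $t$, and suppose $\phi({}^tntn)\ne0$. Let $\Lambda_i$ be the orthogonal projection of $\Lambda=n\OO^r$ to $\langle e_i,\dots,e_r\rangle$. Then $\Lambda_i\cap Fe_i=\OO e_i$. Minimality and $K$-invariance give $Q(\Lambda_i)\subset t_i\OO$.

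Let $ce_i+y\in\Lambda_i$ with $y\in\Lambda_{i+1}$. Polarization gives $2c\in\OO$. If also $Q((c+z)e_i+y)\in t_i\OO$, then $z^2+2cz\in\OO$, so $z\in\OO$. Therefore
\[
\Lambda_i=\{x\in Fe_i+\Lambda_{i+1}:Q(x)\in t_i\OO\}.
\]
By descending induction $t$ determines $\Lambda$, and hence $nN(\OO)$.

In particular $\phi_N(t)=\int_N\phi({}^tntn)\,dn$ is non-zero and has a lexicographically lowest term. For $h\ne0$, the function $(\phi*h)_N$ is obtained from $\phi_N$ by a non-zero finite combination of the translations $t\mapsto\varpi^{2\mu}t$, given by the Satake transform of $h$. The lowest terms cannot cancel, so $\phi*h\ne0$.
\end{proof}

\section{The metaplectic group}

\subsection{The cover}\label{ss:cover}

We use the untwisted cover of \cite{KP}, with the block-compatible section $\s$ and cocycle $\chi$ of \cite{BLS}. The following facts are standard.
\begin{itemize}
\item On $T$ one has $\chi(t,t')=\prod_{i<j}(t_i,t_j')$. Note that $(2,2)=(2,-1)=1$.
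\item Each diagonal block carries the cocycle of its own size. Lifts of $\diag(g,1)$ and $\diag(1,g')$ have commutator $(\det g,\det g')$. Lifts of a scalar $z$ and of $g\in\GL_n$ have commutator $(z,\det g)^{n-1}$.
\item Unipotent subgroups lift canonically, compatibly with conjugation.
\item On $\GL_2$ one has Kubota's formula
\[
\chi(g,g')=\Bigl(\frac{x(gg')}{x(g)},\frac{x(gg')}{x(g')\det g}\Bigr),
\]
where $x(g)=g_{21}$ if $g_{21}\ne0$ and $x(g)=g_{22}$ otherwise. The section $\s$ gives the canonical lift on both root groups.
\end{itemize}

\begin{lemma}\label{l:steinberg}
Let $a,b\in F^\times$ with $D=ab-1\ne0$. In $\tGL_2(F)$,
\[
x_{12}(1/b)\,\s(\diag(D/b,b))\,x_{21}(1/b)=x_{21}(1/a)\,\s(\diag(a,D/a))\,x_{12}(1/a).
\]
\end{lemma}

\begin{proof}
By Kubota's formula the two sides are $\s\left(\begin{smallmatrix}a&1\\1&b\end{smallmatrix}\right)$ multiplied by $(b,-D)$ and by $(a,-D)$. The product of these signs is $(ab,1-ab)=1$.
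\end{proof}

For a subgroup $H\subset G$ put $H(4)=H\cap K(4)$. If $p$ is odd, $K(4)=K$ has a canonical splitting \cite{KP}. If $p=2$, we use three facts about $1+4\OO$: it is orthogonal to $\OO^\times$ for the Hilbert symbol, its subgroup $1+4\varpi\OO$ consists of squares, and its non-squares $u$ satisfy $(u,\varpi)=-1$.

\begin{lemma}\label{l:split}
If $p=2$, the set $\bar N(4)\,\s(T(4))\,N(4)$ is a normal subgroup of $\tK$ lifting $K(4)$.
\end{lemma}

\begin{proof}
The set is stable under conjugation by $\tT(\OO)$. Let $b,c\in\OO$, one of them in $4\OO$, and put $u=1+bc$. Kubota's formula gives
\[
x_{12}(b)x_{21}(c)=\pm x_{21}(c/u)\,\s(\diag(u,u^{-1}))\,x_{12}(b/u),
\]
with sign $(u,b)=(u,-c)$ when $bc\ne0$. Either one of $b,c$ is a unit or $u$ is a square, so the sign is $1$. Let $\alpha$ be a simple root, and let $U,\bar U$ be the unipotent radicals attached to the Levi subgroup with roots $\pm\alpha$. Our set equals $\bar U(4)\,x_{-\alpha}(4\OO)\s(T(4))x_\alpha(4\OO)\,U(4)$. By the formula it is stable under conjugation by $x_{\pm\alpha}(\OO)$, and hence by $\tK$. It is stable under right multiplication by $\s(T(4))N(4)$, so also by the conjugate $\bar N(4)$ of $N(4)$. It is therefore a group.
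\end{proof}

We identify $K(4)$ with this lift, in every rank.

\subsection{Exceptional representations}\label{ss:exc}

An exceptional representation of $\tGL_n(F)$ is the unique irreducible subrepresentation of $\Ind\sigma$, where $\sigma(\s(t^2))=\delta(t^2)^{-1/4}$. For even $n$ there is only one, denoted $\Theta_n$. For odd $n$ they are quadratic twists of each other, distinguished by their central characters. Jacquet modules are unnormalized. We use the following known properties of an exceptional representation $\Theta$.

\begin{itemize}
\item[(E1)] $\Theta$ is unitarizable and $\Theta_N=\delta^{1/2}\sigma$. If $p$ is odd and $\sigma^{T(\OO)}\ne0$, then $\Theta^K$ is a line. See \cite[Theorems I.2.9 and II.2.1]{KP}.
\item[(E2)] For a standard parabolic subgroup $MU$, the restriction of $\Theta_U$ to any one block of $\widetilde M$ is a direct sum of exceptional representations, twisted by a power of $|\det|$. See \cite{BG} and \cite[\S5]{Ka}.
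\item[(E3)] Let $n$ be even and let $V$ be the unipotent radical of type $(1,n-1)$. The coinvariants of $\Theta_n$ for the character $\psi(v_{12})$ of $V$ form the representation $\Theta_{n-2}\otimes|\det|^{-1/2}$ of the lower block $\tGL_{n-2}(F)$. Here $\Theta_0$ is a line. This combines the computation of the second derivative with the vanishing of the higher ones, for which see \cite{BG} and \cite[\S5]{Ka}. For the vanishing when $p=2$, see \cite{FKS,K1}.
\item[(E4)] The restriction of $\Theta_2$ to $\tSL_2(F)$ is the sum of the even parts of the $\omega_{\epsilon x^2}$, for $\epsilon\in F^\times/F^{\times2}$. If $\lambda$ is the $\psi$-Whittaker functional, then $v\mapsto\bigl(x\mapsto|x|^{-1/2}\lambda(\s(\diag(x^2,1))v)\bigr)$ is an $\tSL_2(F)$-map to $\omega_{x^2}$. See \cite{GPS}.
\end{itemize}
We also use Jacquet's lemma and the Bernstein decomposition, which hold for covers \cite{KS}.

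\begin{lemma}\label{l:torus}
Let $\sigma$ be a genuine irreducible representation of $\tT$. If its central character is trivial on the central elements of $\s(T(4))$, then $\sigma^{T(4)}$ is an irreducible representation of $\tT(\OO)$ of dimension $|2|^{-m}$. Otherwise $\sigma^{T(4)}=0$.
\end{lemma}

\begin{proof}
The commutator pairing on $T$ is $\prod_{i\ne j}(t_i,t_j')$. Its radical $T'$ is generated by the squares, together with the scalars if $r$ is odd. So $\sigma$ is a Heisenberg representation of dimension $[F^\times:F^{\times2}]^m=(4/|2|)^m$. The image of $T(4)$ in $T/T'$ is isotropic of order $4^m$, and its orthogonal is the image of $T(\OO)$.
\end{proof}

The quotient $\gamma(2u)/\gamma(2)$ equals $1$ for units $u\equiv1\bmod4$. So the first case of the lemma applies to $\Theta_N$ for our choice of $\Theta$. Jacquet's lemma, or (E1) for odd $p$, shows that $\rho\ne0$.

\subsection{Rank one}

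\begin{lemma}\label{l:rankone}
The space of vectors of $\omega_{\epsilon x^2}$ fixed by $x_{12}(\OO)$ and $x_{21}(4\OO)$ is zero if $\val(\epsilon/2)$ is odd. If $\epsilon=2u$ with $u\in\OO^\times$, it is spanned by $\one_\OO$. This vector generates the irreducible representation $W_u$ of $\tSL_2(\OO)$ on the functions on $\frac12\OO/\OO$. If $p=2$, then:
\begin{enumerate}
\item The functions $\one_{x+\OO}$ are eigenvectors of $x_{12}(\OO)$, with distinct characters. The characters of $\frac12\OO/\OO$ are eigenvectors of $x_{21}(\OO)$, with distinct characters.
\item Each $\one_{x+\OO}$ is the image of $\one_\OO$ under a complex measure on $x_{21}(\OO)$ of total mass $1$.
\item $W_u$ depends only on the class of $u$ in $\OO^\times/\OO^{\times2}(1+4\OO)$, a group of order $|2|^{-1}$. The character $\Psi(-b/4)$ of $x_{12}(\OO)$ occurs for exactly one class.
\end{enumerate}
\end{lemma}

\begin{proof}
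We may take $\epsilon\in2\OO^\times\cup2\varpi\OO^\times$. The invariance says that $\varphi$ is supported in $\OO$ and $w\varphi$ in $\frac12\OO$. The second condition means that $\varphi$ is periodic under $2\epsilon^{-1}\OO$. This gives the fixed vectors.

On $\one_{x+\OO}$, the element $x_{12}(b)$ acts by $\Psi(ubx^2)$, and squaring is injective from $\frac12\OO/\OO$ to $\frac14\OO/\OO$. The element $w$ acts on $W_u$ by a multiple of the finite Fourier transform. This proves (1) and (3). Each $\one_{x+\OO}$ has a non-zero component along every character of $\frac12\OO/\OO$, and its component along the trivial character is independent of $x$. This proves irreducibility and (2).
\end{proof}

\section{The integral $J$}

Put $\cJ f(t)=|\det t|^{(1-r)/4}\prod_i|t_i|^{r-i}J(f,t)$. Then $f$ matches $\phi$ if and only if $\cJ f=\cI\phi$. The proof of Lemma~\ref{l:parseval}, applied to the first row and the first column together, gives for $f\in C_c^\infty(\tG)$
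\begin{equation}\label{e:parsevalJ}
\int_G|f(g)|^2|\det g|^{r/2}dg=\int_{(N\backslash P)^2}\|\cJ(f^{x,y})\|^2\,dx\,dy .
\end{equation}
Here $f^{x,y}(g)=|\det xy|^{r/4}f({}^tx\,g\,y)$, with arbitrary lifts. In particular, \emph{if $\cJ$ kills all two-sided translates of $f$, then $f=0$}.

\subsection{The Shalika model}

Let $\Pi=\Theta_{2r}$, and label the coordinates $1,\dots,r,1',\dots,r'$. For $A\subset\{1,\dots,r\}$, let $U_A$ be generated by the root groups $(i,c)$, where $i\in A$ and $c$ is any of the $2r$ indices outside $A$. Put $\psi_A(u)=\psi(\sum_{i\in A}u_{ii'})$. Twisted Jacquet modules of this kind were studied by Kaplan; see \cite{KM}.

\begin{lemma}\label{l:coinv}
As a representation of the block on the indices outside $A\cup A'$,
\[
\Pi_{U_A,\psi_A}\simeq\Theta_{2r-2|A|}\otimes|\det|^{-|A|/2}.
\]
\end{lemma}

\begin{proof}
Recall the smooth Stone--von Neumann theorem \cite[Chapter 2]{MVW}. Let a Heisenberg group with polarization $\mathcal X,\mathcal Y$ act smoothly on $V$ with central character $\psi$. Then $v\mapsto(x\mapsto[xv])$ is an isomorphism $V\simeq C_c^\infty(\mathcal X,V_{\mathcal Y})$. In particular $V_{\mathcal X}\simeq V_{\mathcal Y}$.

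Fix $a\in A$. Let $\mathcal X$ and $\mathcal Y$ be generated by the root groups $(i,a')$ and $(a,i)$ respectively, for $i\in A\setminus\{a\}$. Let $C$ be generated by the root groups of $U_A$ not in $\mathcal X$. The theorem applies to $\Pi_{C,\psi_A}$, so we may replace $U_A=C\mathcal X$ by $C\mathcal Y$. This group consists of the whole row $a$ and of the group $U_{A\setminus\{a\}}$ on the indices other than $a,a'$. Now use (E3) and induction.
\end{proof}

Let $U$ be the group of matrices $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, $b\in M_r(F)$. By the lemma there is a non-zero functional $\ell$ on $\Pi$, unique up to a scalar, with $\ell(u(b)v)=\psi(\tr b)\ell(v)$. Let $\iota,\iota'$ embed $\tG$ as the upper and lower diagonal blocks, and put
\[
f_v(g)=|\det g|^{-r/4}\,\ell(\iota(g)v).
\]
By uniqueness, the cover of the diagonal copy of $G$ acts on $\ell$ by a character, which is trivial on unipotent elements. Hence, for $x\in\tG$ and $z\in F^\times$,
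\begin{equation}\label{e:action}
\begin{aligned}
f_{u(b)v}(g)&=\psi(\tr gb)f_v(g),& f_{\iota(x)v}(g)&\doteq f_v(gx),\\
f_{\iota'(x)v}(g)&\doteq(\det x,\det g)f_v(x^{-1}g),\qquad& f_{\s(z1_{2r})v}(g)&\doteq(z,\det g)f_v(g).
\end{aligned}
\end{equation}
Here $\doteq$ means equality up to a non-zero constant, which is $1$ for unipotent $x$. So $f_v$ has bounded support in $M_r(F)$ and is bi-invariant under a compact open subgroup. The space of all $f_v$ is stable under left and right translations.

\begin{lemma}\label{l:L2}
For all $v\in\Pi$ we have $\cJ f_v\in\sL$.
\end{lemma}

\begin{proof}
The action of $U$ makes $\Pi$ a module over $C_c^\infty(M_r(F))$ under pointwise multiplication \cite{BZ}. Its stalk at $g\in G$ is a line, detected by $\ell\circ\iota(g)$. So $v\mapsto\ell(\iota(\cdot)v)$ identifies $C_c^\infty(G)\Pi$ with $C_c^\infty(\tG)$. The invariant inner product of $\Pi$ becomes a right invariant inner product for which multiplication by real functions is self-adjoint. It is therefore a multiple of the $L^2$ product. For compact open $E\subset G$, the function $\one_E$ acts on $\Pi$ as an orthogonal projection, so $\int_E|\ell(\iota(g)v)|^2dg\le C\|v\|^2$. Now apply \eqref{e:parsevalJ} to the restriction of $f_v$ to each shell and sum. These restrictions have compact support and are bi-invariant under one fixed open subgroup.
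\end{proof}

\subsection{The transform $\cF$}

Let $H_j\simeq\tSL_2(F)$ be generated by the root groups $(j,j')$ and $(j',j)$. Let $w_j\in H_j$ correspond to $w$. We keep the notation $t(x)$, $y(c)$, $c^\pm$, $F^<$, $F^>$, $N'$ of the proof of Proposition~\ref{p:hankelI}.

\begin{lemma}\label{l:weil}
The function
\[
\varphi_v(c,c',x)=|\det t(x)|^{(1-r)/4}\,f_v\bigl({}^ty(c)\,\s(t(x))\,y(c')\bigr)
\]
extends to a Schwartz function on $F^{2r-1}$. The map $v\mapsto\varphi_v$ intertwines the action of $H_j$ with $\omega_Q$, where $Q=\epsilon x^2+\sum_{i\ne j}a_ic_ic_i'$.
\end{lemma}

\begin{proof}
Replace $v$ by $\iota(\s(t(1)))v$ and $c_i'$ by $a_ic_i'/\epsilon$. This conjugates $H_j$ by $\diag(\epsilon,1)$, which multiplies the quadratic form of a Weil representation by $\epsilon$. So we may assume $t(1)=1$.

Let $A=\{1,\dots,r\}\setminus\{j\}$, and let $Z$ be generated by the root groups $(i,k')$ with $i,k\in A$. A Heisenberg group acts on $\Pi_{Z,\psi_A}$. It is polarized by the group $\mathcal Y$ generated by the root groups $(i,j),(i,j')$ for $i\in A$, and by the group $\mathcal X$ of elements
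\[
\eta(u,c)=\prod_{k\in A}x_{jk'}(u_k)\,x_{j'k'}(c_k).
\]
Since $Z\mathcal Y=U_A$, Lemma~\ref{l:coinv} gives $\Pi_{Z,\psi_A}\simeq C_c^\infty(\mathcal X,E)$, with $E=\Theta_2\otimes|\det|^{(1-r)/2}$. The isomorphism sends $v$ to $\Xi_v(u,c)=[\eta(u,c)v]$. The group $H_j$ acts on $E$, and linearly on each column ${}^t(u_k,c_k)$.

Let $\lambda$ be the Whittaker functional of $E$. The functional $v\mapsto\int\lambda(\Xi_v(u,0))\,du$ is non-zero and transforms under $U$ as $\ell$ does, so we may take it to be $\ell$. By \eqref{e:action},
\[
f_v\bigl({}^ty(c)\s(t(x))y(c')\bigr)=|x|^{-r/2}\,\ell\bigl(\iota(\s(t(x))y(c'))\,\eta(0,-c)v\bigr).
\]
Moving $\eta(u,0)$ past $\iota(\s(t(x)))$ gives a Jacobian $|x|^{2(r-1)}$. Moving it past $\iota(y(c'))\in\mathcal Y$ gives the factor $\psi(-c'\cdot u)$. Thus
\[
\varphi_v(c,c',x)=\int|x|^{r-3/2}\,\lambda\bigl(\s(\diag(x^2,1))\,\Xi_v(u,-c)\bigr)\,\psi(-c'\cdot u)\,du .
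\]
By (E4), the integrand realizes $\omega_{x^2}$ in the variable $x$. The partial Fourier transform in $u$ turns the linear action of $\mathrm{SL}_2(F)$ into the Weil representation of $\sum c_ic_i'$.
\end{proof}

The matrix $X_j(a)$ has the lift ${}^ty(c^+)\s(t(x))y(c^+)$ coming from the index $j$. It also has the lift ${}^ty(c^-)\s(t(x))y(c^-)$ coming from the index $j+1$, with the data $\epsilon,x$ of that index. By Lemma~\ref{l:steinberg} and block compatibility these lifts agree. Call the common lift $\widetilde X_j(a)$; for $j=0,r$ it is $\s(a)$. Put
\[
\cJ_jf(a)=|2|^{\frac{r(r-1)}2}|\det X_j(a)|^{\frac{1-r}4}\prod_{i\le j}\Bigl|\frac{a_i}2\Bigr|^{j-i}\prod_{i>j}\Bigl|\frac{a_i}2\Bigr|^{i-j-1}\int_{(N^j)^2}f({}^tu\widetilde X_j(a)u')\,\theta_j(uu')\,du\,du' .
\]
Thus $\cJ_r=\cJ$. Put $\mathbf w=w_1\cdots w_r$, a lift of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in\GL_{2r}(F)$.

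\begin{proposition}\label{p:hankelJ}
We have $\cF\cJ f_v=\cJ_0f_{\mathbf wv}$. The map $v\mapsto f_v$ is injective.
\end{proposition}

\begin{proof}
For $Q$ as in Lemma~\ref{l:weil}, Fourier inversion gives
\begin{multline*}
\int_{(F^>)^2}(\omega_Q(w)\varphi)(c^-+c,c^-+c',\cdot)\,\psi(-c_{j+1}-c'_{j+1})\,dc\,dc'\\
=C\,\omega_{\epsilon x^2}(w)\int_{(F^<)^2}\varphi(c^++c,c^++c',\cdot)\,\psi(c_{j-1}+c'_{j-1})\,dc\,dc',
\end{multline*}
with $C=\prod_{i<j}|a_i/2|\prod_{i>j}|a_i/2|^{-1}$. The groups $\iota(N')$ and $\iota'({}^tN')$ commute with $H_j$. Integrating over them as in Proposition~\ref{p:hankelI} gives $\cJ_{j-1}f_{w_jv}=\cF_j\cJ_jf_v$. With Lemma~\ref{l:L2}, this proves the first assertion.

The kernel of $v\mapsto f_v$ is stable under the parabolic subgroup of type $(r,r)$, by \eqref{e:action}. If $v$ is in the kernel, the first assertion shows that $\cJ_0$ kills all translates of $f_{\mathbf wv}$. Up to translations, a change of variable and a nowhere vanishing factor, $\cJ_0$ is $\cJ$. So $f_{\mathbf wv}=0$ by \eqref{e:parsevalJ}, applied on each shell. The kernel is therefore a proper subrepresentation of $\Pi$, hence zero.
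\end{proof}

\subsection{The basic function}

Let $\mathcal V\subset\Pi$ be the space fixed by $U(\OO)$ and by the group $K(4)$ of rank $2r$. For $v\in\mathcal V$, the vector $\mathbf wv$ is fixed by $U(4)$. By \eqref{e:action}, $f_v$ is supported in $2M_r(\OO)$ and $f_{\mathbf wv}$ in $\frac12M_r(\OO)$. Put $\Phi_v(g)=f_v(\s(2\cdot1_r)g)$, a function supported in $M_r(\OO)$. The space of all $\Phi_v$ is stable under left and right translation by $\tK$.

\begin{lemma}\label{l:levelJ}
For $v\in\mathcal V$ and $x,y\in\tG$, the function $\cJ({}_x(\Phi_v)_y)$ has level $\val\det xy$.
\end{lemma}

\begin{proof}
By \eqref{e:action}, ${}_x(\Phi_v)_y\doteq f_{lv}$, where $l$ lies over a scalar multiple of $\diag(y^{-1},x/2)$. This function is supported in $xM_r(\OO)y$. Conjugation by $\mathbf w$ exchanges the two blocks of $l$, so $f_{\mathbf wlv}$ is supported in $y^{-1}M_r(\OO)x^{-1}$. Apply Proposition~\ref{p:hankelJ}.
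\end{proof}

\begin{proposition}\label{p:basic}
There is a unique function $\Phi$ of the form $\Phi_v$, $v\in\mathcal V$, whose restriction to $\tK$ is $e_\rho$. It is invariant under conjugation by $\tK$, and $\Phi=e_\rho*\Phi*e_\rho$.
\end{proposition}

\begin{proof}
Suppose $\Phi_v$ vanishes on $\tK$. By Lemma~\ref{l:levelJ} and Proposition~\ref{p:level}, $\cJ$ kills all its translates, so $\Phi_v=0$ and $v=0$. Thus $v\mapsto\Phi_v|_{\tK}$ embeds the $\iota(\tK)$-module $\mathcal V$ in the right regular representation, with image stable under left translations. The image therefore contains all coefficients of all constituents of $\mathcal V$. It remains to show that each constituent of $\rho$ occurs in $\mathcal V$; the last assertions then follow from uniqueness.

For odd $p$ this follows from (E1). Let $p=2$ and $Y=\Pi_U$. By Jacquet's lemma, $\mathcal V$ maps onto $Y^{K(4)\times K(4)}$, and this space is non-zero by Lemma~\ref{l:torus} in rank $2r$. Let $K'\subset\iota'(K(4))$ be the subgroup of index two on which the determinant is a square. It commutes with $\iota(\tG)$ and with the scalars. By (E2), the $\iota(\tG)$-module $Y^{K'}$ is a non-zero sum of exceptional representations, up to a power of $|\det|$. The scalars make it stable under quadratic twists, so $\Theta$ occurs. Hence $\rho$ occurs in $Y^{K(4)\times K'}$.

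This last space is the sum of two eigenspaces for $\iota'(K(4))/K'$, both stable under $\iota(\tK)$. Take a lift of $\diag(\varpi1_r,1_r)$ if $r$ is odd, and of $\diag(1_r,\varpi1_r)$ if $r$ is even. It commutes with $\iota(\tG)$, and its commutator with $\iota'(k)$ is $(\varpi,\det k)$. So it exchanges the two eigenspaces. Each constituent of $\rho$ therefore occurs in $Y^{K(4)\times K(4)}$.
\end{proof}

\begin{lemma}\label{l:constant}
For $v\in\mathcal V$ put $C_v(t)=\prod_i|t_i|^{r-i}\int_N\Phi_v(\s(t)n)\,dn$. Then $C_v$ is supported on the elements $\tau x^2$, with $\tau\in T(\OO)$ and $x\in T\cap M_r(\OO)$. On these,
\[
C_v(\tau x^2)=|\det x|^{(r-1)/2}C_v(\tau).
\]
\end{lemma}

\begin{proof}
Fix $j$. An upper triangular matrix with diagonal $t(x)$ is uniquely of the form ${}^ty(c)\,t(x)\,y(c')\,u$, with $c\in F^>$, $c'\in F^<$ and $u$ upper unipotent on the indices $\ne j$. The additive measure on such matrices is $dc\,dc'\,du$, times a factor independent of $x$. The subspace $F^>\times F^<$ is maximal isotropic for $\sum a_ic_ic'_i$, so integration over it is invariant under the Weil representation. By Lemma~\ref{l:weil}, the function $x\mapsto|x|^{(1-r)/2}C_v(t(x)/2)$ is thus the image of $v$ under an $H_j$-map $\Pi\to\omega_{\epsilon x^2}$. The vector $v$ is fixed by $x_{jj'}(\OO)$ and $x_{j'j}(4\OO)$. Apply Lemma~\ref{l:rankone} for each $j$.
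\end{proof}

\section{Transfer and the Hecke algebra}

\subsection{Proof of Theorem B}

Let $\tilde h_i$ be the restriction of $\Phi$ to the shell $\val\det=2i$. Thus $\tilde h_0=e_\rho$ and $\tilde h_i\in\widetilde{\cH}$.

Let $f_1,f_2$ be compactly supported genuine distributions on $\tG$, each supported in one shell. Then $f_1*\Phi*f_2$ is a finite combination of translates ${}_x\Phi_y$, all with the same value of $\val\det xy$. By Lemma~\ref{l:levelJ} and Proposition~\ref{p:level}, there is a unique $\phi\in L^2(S)^K$ with $\cI\phi=\cJ(f_1*e_\rho*f_2)$, and it satisfies $\cI(\phi*h_i)=\cJ(f_1*\tilde h_i*f_2)$. We may repeat the argument with $f_1*\tilde h_i$ in place of $f_1$. By induction, for every non-commutative polynomial $A$,
\begin{equation}\label{e:transfer}
\cJ\bigl(f_1*A(\tilde h_1,\tilde h_2,\dots)*f_2\bigr)=\cI\bigl(\phi*A(h_1,h_2,\dots)\bigr).
\end{equation}

A function is determined by the values of $\cJ$ on its translates. So \eqref{e:transfer} has three consequences.
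\begin{itemize}
\item The assignment $h_i\mapsto\tilde h_i$ defines a homomorphism $\cH^+\to\widetilde{\cH}$.
\item Its image is central in $e_\rho*C_c^\infty(\tG)*e_\rho$. Indeed, for $f$ in this algebra and supported in one shell, the corresponding translates of $f*\tilde h$ and $\tilde h*f$ have the same image under $\cJ$.
\item The image of $\one_{\varpi K}$ is the translate of $e_\rho$ by the central element $\s(\varpi^21_r)$, because $\mathfrak t(\varpi^2t)=\mathfrak t(t)$.
\end{itemize}
The last image is invertible. So the homomorphism $h\mapsto\tilde h$ and the identity \eqref{e:transfer} extend to $\cH$.

Take $f_1={}_xB_1$ and let $f_2$ be the point mass at $y$. Let $\mathfrak a$ be the ideal in Theorem B. For $h\in\cH^+$ the function ${}_x(B*\tilde h)_y$ is supported in $xM_r(\OO)y$, so $\cI(\phi*h)$ is supported in $\{t_1\in\mathfrak a\}$. By Corollary~\ref{c:support}, $\phi$ is supported in $\{s_{11}\in\mathfrak a\}$. By $K$-invariance, every $s$ in its support has entries in $\frac12\mathfrak a$. Also $\phi$ is supported in the shell of $xy$. Hence its support is compact, and Theorem B follows for this homomorphism. \qed

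\medskip
We check that it has the property stated in Proposition~\ref{p:satake}. Let $\pi=\Ind\sigma$ and $\varphi\in\pi$. By the Iwasawa decomposition,
\[
\pi(f)\varphi(1)=\int_K\int_T\Bigl(\prod_i|t_i|^{r-i}\int_Nf(\s(t)nk)\,dn\Bigr)|\det t|^{\frac{1-r}2}\sigma(\s(t))\varphi(k)\,d^\times t\,dk .
\]
Apply Lemma~\ref{l:constant} to the right $\tK$-translates of $\Phi$. This gives
\[
\pi(\tilde h_i)\varphi(1)=q^{i(r-1)/2}\sum_{\mu\in\mathbb N^r,\ |\mu|=i}z(\sigma)^\mu\;\pi(e_\rho)\varphi(1)=\hat h_i(z(\sigma))\,\pi(e_\rho)\varphi(1).
\]
Both operators commute with $\tK$, so $\pi(\tilde h)=\hat h(z(\sigma))\pi(e_\rho)$ for all $h$. For odd $p$, the rest of Proposition~\ref{p:satake} is the usual metaplectic Satake isomorphism. For the remainder of this section let $p=2$.

\subsection{The structure of $\rho$}

\begin{lemma}\label{l:principal}
An irreducible representation of $\tG$ that contains a constituent of $\rho$ or of $\rho^\vee$ is a subquotient of a principal series.
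\end{lemma}

\begin{proof}
Consider a Bernstein component attached to a Levi subgroup $M\ne T$, and let $e'$ be the projection of $e_\rho$ to it. By centrality, each $\tilde h_i$ acts by a scalar on the image of $\pi(e_\rho)$ when $\pi$ is irreducible. For $\pi$ in this component, these scalars satisfy monic equations over the ring of regular functions on the torus of unramified characters of $M$. That torus has dimension less than $r$. So there is a non-zero $h\in\mathbb C[h_1,\dots,h_r]$ such that $\tilde h$ kills every irreducible representation in the component. Hence $e'*\tilde h=0$.

The function $e'$ is a finite combination of translates of $e_\rho$. By Theorem B, each translate of $e'$ matches some $\phi\in C_c^\infty(S)^K$ with $\phi*h=0$. Lemma~\ref{l:leading} gives $\phi=0$. Therefore $e'=0$. This treats $\rho^\vee$, and $\rho$ follows by duality.
\end{proof}

For a compact group $H$ write $[H]$ for the operator of averaging over $H$.

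\begin{proposition}\label{p:rho}
The representation $\rho$ is irreducible, and $\rho^{N(\OO)}$ is an irreducible $\tT(\OO)$-module of dimension $|2|^{-m}$. For every standard parabolic subgroup $MU$, the $\widetilde M(\OO)$-module $\rho^{U(\OO)}$ is generated by $\rho^{N(\OO)}$, and the maps
\[
\rho^{U(\OO)}\to(\Theta_U)^{M(4)},\qquad[\bar U(\OO)]:\rho^{U(\OO)}\to\rho^{\bar U(\OO)}
\]
are bijective.
\end{proposition}

\begin{proof}
For a lift $w$ of a permutation matrix, let $A_w=[N(\OO)]\,w$, acting on $\rho^{N(\OO)}$. When lengths add, $A_wA_{w'}=A_{ww'}$. We first show that every $A_w$ is invertible.

Let $t=\s(\diag(1,\dots,1,4))$, and let $\bar V$ be the lower unipotent radical of type $(r-1,1)$. The function $k\mapsto\Phi(tk)$ on $\tK$ is a coefficient of $\rho$. It is left invariant under $\bar V(\OO)$, because $t\bar V(\OO)t^{-1}\subset K(4)$. The matrix $tn$ is integral only for $n\in N(\OO)$, so Lemma~\ref{l:constant} gives
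\[
\int_{N(\OO)}\Phi(tnk)\,dn=|2|^{(r-1)/2}\int_{N(\OO)}e_\rho(nk)\,dn .
\]
Write the component of $\Phi(tk)$ at an irreducible constituent $\rho'$ as $\tr(D\rho'(k))$. Then $D=D[\bar V(\OO)]$, and $D[N(\OO)]$ is a non-zero multiple of $[N(\OO)]$. So $[\bar V(\OO)]$ is injective on $\rho^{N(\OO)}$. This says that $A_w$ is injective for an $r$-cycle $w$ whose reduced expression contains every simple reflection. Hence all $A_w$ are invertible. In particular $[\bar N(\OO)]$ is injective on $\rho^{N(\OO)}$.

Put $\Gamma=K(4)N(\OO)$, so that $\rho^{N(\OO)}=\Theta^\Gamma$. A lift $\beta$ of $\left(\begin{smallmatrix}0&1_{r-1}\\4&0\end{smallmatrix}\right)$ normalizes $\Gamma$: it permutes its root subgroups and, as $4$ is a square, normalizes $\s(T(4))$. The element $a_i=\s(\diag(4\cdot1_i,1_{r-i}))$ has the form $w\beta^i$, so $[\Gamma]a_i$ is invertible on $\Theta^\Gamma$. The same holds for their product $[\Gamma]a$, where $a=a_1\cdots a_{r-1}$ strictly contracts $N$. A vector of $\Theta^\Gamma$ that vanishes in $\Theta_N$ is killed by a power of $[\Gamma]a$. With Jacquet's lemma this gives $\rho^{N(\OO)}\simeq(\Theta_N)^{T(4)}$, and Lemma~\ref{l:torus} applies. Every constituent of $\rho$ has an $N(\OO)$-fixed vector, since $\Theta$ embeds in a principal series. So $\rho$ is irreducible.

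Let $\kappa$ be an irreducible $\widetilde M(\OO)$-submodule of $\rho^{U(\OO)}$. Choose an irreducible representation $\pi_M$ of $\widetilde M$ containing $\kappa$. The representation induced from $\pi_M$ contains $\rho$. By Lemma~\ref{l:principal}, $\pi_M$ therefore embeds in a principal series of $\widetilde M$, so $\kappa$ meets $\rho^{N(\OO)}$ non-trivially. This proves the assertion about generation. It also proves that both maps are injective, since their kernels are $\widetilde M(\OO)$-stable and meet $\rho^{N(\OO)}$ trivially. The first map is surjective by Jacquet's lemma. The second is surjective by comparison of dimensions, since the same argument applies to the opposite parabolic subgroup.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:satake}]
By Frobenius reciprocity, Proposition~\ref{p:rho} and Lemma~\ref{l:torus}, $\rho^\vee$ occurs at most once in $\Ind\sigma$. The $\sigma$ for which it occurs form one orbit under the unramified characters of $T$. In this orbit, $z(\sigma)$ determines $\sigma$ up to a twist by $(-1)^{\val\det}$. An element $f\in\widetilde{\cH}$ therefore acts on the copy of $\rho^\vee$ by a Laurent polynomial in $z(\sigma)$. This polynomial is symmetric, since Weyl conjugate $\sigma$ give the same composition factors. By Lemma~\ref{l:principal} it determines $f$. It equals $\hat h$ when $f=\tilde h$, and $h\mapsto\hat h$ is an isomorphism onto the symmetric Laurent polynomials.
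\end{proof}

Let $M_jU_j$ be the standard parabolic subgroup with a block $\GL_2$ at $\{i,i+1\}$ for each $i\equiv j\bmod2$, $1\le i<r$, and all other blocks of size one.

\begin{corollary}\label{c:mult}
Under the product of the groups $\tSL_2(\OO)$ in $\widetilde M_j$, the space $\rho^{U_j(\OO)}$ is a sum of $|2|^{-m}$ representations $\bigotimes W_{u_i}$. All tuples of classes $(u_i)$ occur equally often. The character $\vartheta_j$ has multiplicity one in $\rho$, unless $r$ and $j$ are both even, when it has multiplicity $|2|^{-1}$. The same statements hold for the opposite subgroups.
\end{corollary}

\begin{proof}
By (E2) and (E4), $\Theta_{U_j}$ is a sum of tensor products of even Weil representations. By Proposition~\ref{p:rho} and Lemma~\ref{l:rankone}, $\rho^{U_j(\OO)}$ is then a sum of representations $\bigotimes W_{u_i}$. Each of these contains exactly one line of $\rho^{N(\OO)}$. The group $\tT(\OO)$ permutes the tuples of classes transitively. Any $\vartheta_j$-eigenvector is fixed by $U_j(\OO)$. Finally, $M_j$ has $m$ blocks of size two, or $m-1$ if $r$ and $j$ are both even. Apply Lemma~\ref{l:rankone}(3). For the opposite subgroups, conjugate by the long Weyl element.
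\end{proof}

\section{Theorem A follows from Theorem B}

Let $(a,a')=(d_r,d_r^{-1})$ if $i=0$, and $(a,a')=(d_1,\frac12d_1)$ if $i=1$. Let $B$ be a non-zero coefficient of $\rho$ with the equivariance under $N(\OO)\times N(\OO)$ required of $B_i$. Matching and the action of $\cH$ on $S$ are both compatible with multiplication by a quadratic character of the determinant. So Theorem B gives $\phi\in C_c^\infty(S)^K$ such that $(B*\tilde h)^{(i)}$ matches $\phi*h$ for all $h$. It remains to identify $\phi$.

We make two preliminary observations. First let $t\in aa'T(\OO)$. Then ${}^tn\,t\,n'\in aKa'$ if and only if ${}^tn\in aKa^{-1}$ and $n'\in a'^{-1}Ka'$. On this set, which has volume $\delta(t)^{-1}$, the equivariance of $B$ cancels $\theta(nn')$. Hence
\begin{equation}\label{e:vertex}
\mathfrak t(t)\,I(\phi,t)=\delta(t)^{-1}B^{(i)}(\s(t))\qquad(t\in aa'T(\OO)).
\end{equation}

Next let $r$ be odd and $z\in\OO^\times$. By our choice of central character and of twist, $\s(z)$ acts on $B^{(i)}$ by $c(z)=(\gamma(z)/\gamma(1))^{r(r-1)/2}$. Since $\chi(z,t)=\prod_j(z,t_j)^{j-1}$, both $J(B^{(i)},t)$ and $\mathfrak t(t)$ are multiplied by $c(z)\prod_j(z,t_j)^{j-1}$ under $t\mapsto zt$. By the injectivity of $\cI_K$,
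\begin{equation}\label{e:centre}
\phi(zs)=\phi(s)\qquad(r\text{ odd},\ z\in\OO^\times).
\end{equation}

If $p$ is odd, the support condition of Theorem B confines $\phi$ to $S\cap K$. Every such matrix is $K$-equivalent to some $\tau\in T(\OO)$, and $I(\phi,\tau)=\phi(\tau)$. So \eqref{e:vertex} gives $\phi=B(1)\phi_0$, which proves Theorem A. From now on $p=2$.

\subsection{The function $\phi_1$}

By Corollary~\ref{c:mult}, $B$ is unique up to a scalar. Write $B(k)=\langle\rho(k)v,\bar v\rangle$, with eigenvectors $v\in\rho^{U_1(\OO)}$ and $\bar v\in\rho^{\bar U_1(\OO)}$. By Proposition~\ref{p:rho} the inner product pairs these two spaces perfectly, and both are multiplicity free. Choose $\tau\in T(\OO)$ such that $\s(\tau)v$ and $\bar v$ lie in isomorphic summands $\bigotimes W_{u_i}$. By Lemma~\ref{l:rankone}(1), the first vector is a product of characteristic functions of points and the second is a product of characters. So $B(\s(\tau))\ne0$, and $\phi\ne0$ by \eqref{e:vertex}.

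By Theorem B and $K$-invariance, any $s$ in the support of $\phi$ satisfies ${}^txsx\in2\OO$ for all $x\in\OO^r$, and $|\det s|=|\det t^\circ|$. So $s$ lies in the support of $\phi_1$. Non-degenerate quadratic forms over $\OO$ are classified as follows (see \cite[\S93]{OM}). For odd $r$ they form a single orbit under $K$ and scaling by units. For even $r$ they form two $K$-orbits, distinguished by the square class of $(-1)^m\det s\in\OO^{\times2}(1+4\OO)$.

Let $t=t^\circ\diag(1,\dots,1,u)$ with $u\in1+4\OO$. Write $n\in N$ as $n_Mn_U$ according to $M_1U_1$. Then $\phi_1({}^tntn)\ne0$ if and only if $n_U$ is integral and each of the $m$ off-diagonal entries of $n_M$ lies in $\frac12+\OO$. Indeed, $y^2\equiv1\bmod4$ is equivalent to $y\equiv1\bmod2$, and the resulting $2\times2$ blocks are unimodular. Hence $I(\phi_1,t)=\Psi(1/2)^m$. We also have $\mathfrak t(t)=\mathfrak t(t^\circ)$. Finally $B^{(1)}(\s(t))=B(\s(\tau^\circ))$, because the twist $(2,u)^m$ cancels the cocycle and $B$ is invariant under $K(4)$.

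For odd $r$, \eqref{e:centre} shows that $\phi=c\,\phi_1$ for a constant $c$. For even $r$, \eqref{e:vertex} at the points $t$ above shows that $\phi$ takes the same value on both orbits, so again $\phi=c\,\phi_1$. In both cases
\[
c\,\Psi(1/2)^m\,\mathfrak t(t^\circ)=\delta(t^\circ)^{-1}B(\s(\tau^\circ)).
\]
Since $c\ne0$, we can normalize $B(\s(\tau^\circ))=1$. As $\Psi(1/2)=\pm1$, this proves part (2).

\subsection{The function $\phi_0$ in odd rank}

Let $r$ be odd. The case $r=1$ is trivial, so let $r\ge3$. Again $B(k)=\langle\rho(k)v,\bar v\rangle$ is unique up to a scalar.

\emph{Non-vanishing.} By Corollary~\ref{c:mult} and Lemma~\ref{l:rankone}(2), $v$ is the image of some $v_0\in\rho^{N(\OO)}$ under a measure of mass one on $\prod_{j\text{ even}}x_{j+1,j}(\OO)$. Likewise $\bar v$ is the image of some $\bar v_0\in\rho^{\bar N(\OO)}$ under a measure of mass one on $\prod_{j\text{ odd}}x_{j,j+1}(\OO)$. These two groups commute and are normalized by $\tT(\OO)$. The first fixes $\bar v_0$ and the second fixes $v_0$. Therefore
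\[
B(\s(\tau))=\langle\s(\tau)v_0,\bar v_0\rangle\qquad(\tau\in T(\OO)).
\]
By Proposition~\ref{p:rho}, this is non-zero for some $\tau$.

\emph{Support.} By Theorem B, $\phi$ is supported where $\det s$ is a unit. The principal minors of elements of $d_rKd_r^{-1}$ are integral. So $I(\phi,t)=0$ unless $t_1,t_1t_2\in\OO$, and the same holds for $\phi'=\phi-\phi\one_{S\cap K}$.

Suppose $\phi'\ne0$. Take $t$, $Q$ and $\Lambda$ as in Lemma~\ref{l:leading} for $\phi'$. Then $t_1,t_1t_2\in\OO$ and $Q(\Lambda)\subset t_1\OO$. We claim that $Q(\Lambda,\Lambda)\subset\OO$. If $t_1\in2\OO$, this follows by polarization. Assume $t_1\notin2\OO$. If $x,y\in\Lambda$ and $|Q(x)|=|t_1|$, minimality gives $Q(x)Q(y)-Q(x,y)^2\in t_1t_2\OO$, and so $Q(x,y)\in\OO$. This applies to $x=e_1$. Thus $Q(e_1+y)\equiv t_1+Q(y)\bmod2\OO$ for all $y\in\Lambda$, and one of $y$ and $e_1+y$ can also serve as $x$. The claim follows. The Gram matrix of $\Lambda$ then lies in $S\cap K$, where $\phi'$ vanishes. This is a contradiction, so $\phi$ is supported in $S\cap K$.

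\emph{Values.} A unimodular lattice of odd rank has an orthogonal basis \cite[93:15]{OM}. So it suffices to compute $\phi$ on $T(\OO)$, where \eqref{e:vertex} gives
\begin{equation}\label{e:values}
\phi(\tau)=B^{(0)}(\s(\tau))/\mathfrak t(\tau).
\end{equation}
For $z\in\OO^\times$, let $z_j\in T(\OO)$ have entries $z$ at $j,j+1$ and $1$ elsewhere. By multiplicity one, $\s(z_j)$ acts by a scalar on $\bar v$ if $j$ is odd, and on $v$ if $j$ is even. We have
\[
\chi(z_j,\tau)=(z,\tau_{j+1}),\qquad\chi(\tau,z_j)=(\tau_j,z).
\]
Up to a factor independent of $\tau$, the ratio $\mathfrak t(z_j\tau)/\mathfrak t(\tau)$ is $(z,\tau_j)^{r-j}(z,\tau_{j+1})^{r-j-1}$. For either parity of $j$ the symbols cancel in \eqref{e:values}. Hence $\phi(z_j\tau)=c_j(z)\phi(\tau)$, with $c_j(z)\ne0$ independent of $\tau$.

The $z_j$ and the scalars generate $T(\OO)$. By \eqref{e:centre} and the non-vanishing above, $\phi$ has no zero on $T(\OO)$. If $\tau_j=1$ and $\tau_{j+1}=z$, then $z_j\tau$ is $K$-equivalent to $\tau$, so $c_j(z)=1$. Thus $\phi$ is a non-zero multiple of $\phi_0$.

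For $\tau=\diag(1,\dots,1,u)$ we have $\mathfrak t(\tau)=\gamma(1)^{r(r-1)/2}$ and $B^{(0)}(\s(\tau))=B(\s(\tau))$. By \eqref{e:values}, $B(\s(\tau))$ is non-zero and independent of $u$. Normalizing it to be $1$ proves part (1) for odd $r$.

\subsection{The function $\phi_0$ in even rank}

Let $r$ be even, and let $B'$ be the coefficient $B_0$ just constructed in rank $r+1$. Put $B(k)=B'(\diag(1,k))$. The vector $v$ defining $B'$ is fixed by the integral points of the unipotent radical of type $(1,r)$. By Proposition~\ref{p:rho} and (E2), $B$ is therefore a coefficient of the representation $\rho$ of rank $r$. It has the equivariance and the normalization required of $B_0$.

The matrix $d_{r+1}$ of size $r+1$ is $\diag(2,d_r)$. Its first entry contributes a commutator $(2,\det g)$, which compensates for the change in the twist. So $B'^{(0)}(\diag(1,g))=B^{(0)}(g)$. The argument for \eqref{e:vertex}, applied to the first row and column only, gives
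\[
J(B'^{(0)},\diag(1,t))=J(B^{(0)},t),\qquad I(\phi_0,\diag(1,t))=I(\phi_0,t).
\]
These integrals vanish unless $|\det t|=1$, in which case $\mathfrak t(\diag(1,t))=\gamma(1)^r\,\mathfrak t(t)$. By the result in rank $r+1$, $B^{(0)}$ matches $\gamma(1)^{-r(r-1)/2}\phi_0$. Theorem B then gives the identity for every $h\in\cH$.

It remains to prove uniqueness. By Corollary~\ref{c:mult}, the coefficients with the required equivariance form a space of dimension $|2|^{-1}$. Conjugation by a unit scalar $z$ shows that this space contains $(z,\det k)B(k)$. On the elements $\s(\diag(1,\dots,1,u))$, these functions give $|2|^{-1}$ distinct characters of $u\in\OO^\times$. So restriction to these elements is injective on the space, and the normalization determines $B_0$. This completes the proof of Theorem A. \qed

\end{document}
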